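\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sw}{\mathsf w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

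\title[Stability of complex curves under SMCF]{Asymptotic stability of complex curves\\ under the skew mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex curve in $\C^2$ with planar ends is asymptotically stable under the skew mean curvature flow. Small localized perturbations, with no symmetry, generate global smooth solutions which converge to a nearby complex curve and scatter on each end. The genus, the number of ends and the total curvature are unrestricted. Conversely, no other minimal surface in $\R^4$ with planar ends is asymptotically stable.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected oriented surface and $F:\mathbb I\times M\to\R^4$ a family of immersions. Write $\bH$ for the mean curvature vector and $J$ for the positive rotation by $\pi/2$ in the normal plane. The skew mean curvature flow (SMCF) is
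\begin{equation}\label{smcf}
(\partial_tF)^\perp=J\bH .
\end{equation}
The tangential velocity only affects the parametrization. The same equation makes sense for $d$-dimensional submanifolds of $\R^{d+2}$, and for $d=1$ it is the vortex filament equation. It models vortex membranes in superfluids \cite{Je} and in ideal fluids \cite{Sh,Kh}, and it is the Hamiltonian flow of the volume for the Marsden--Weinstein form \cite{HV}.

We recall some of the work on $d\ge2$. Song--Sun \cite{SS} and Song \cite{So2} solved the local Cauchy problem for closed submanifolds, and Huang--Tataru \cite{HT1,HT2} developed the local theory at low regularity. Song \cite{So1} showed that the Gauss map is a Schr\"odinger map, and Khesin--Yang \cite{KY} found products of spheres which collapse in finite time. Li \cite{Li1,Li2} proved that planes are globally stable. The assumptions on the perturbation were weakened by Huang--Li--Tataru \cite{HLT}, and Shao--Zhang--Zhou \cite{SZZ} reached the critical Besov space for $d\ge3$. See also Ifrim--Tataru \cite{IT} for general cubic quasilinear Schr\"odinger equations.

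These global results all concern solutions near a plane. However, every minimal surface is a stationary solution of \eqref{smcf}, and one wants to know which of them are stable. To our knowledge, no non-flat one was known to be. We answer the question for all minimal surfaces in $\R^4$ with planar ends. The closest analogues concern timelike minimal surfaces in Minkowski space, where the catenoid is stable up to a codimension one condition; see \cite{DKSW} for symmetric data and \cite{LOS,OS,Tang} for general data in dimensions at least three.

An immersion $X:M\to\R^4=\C^2$ has \emph{planar ends} if, outside a compact set, $M$ is a disjoint union of ends $E_1,\dots,E_m$, and on $E_j$, after a rigid motion depending on $j$,
\[
X(z)=(z,f_j(z)),\quad |z|>R_0,\qquad |\nabla^kf_j|\lesssim_k|z|^{-1-k}\quad(k\ge0).
\]
We enlarge $R_0$ and then dilate so that $R_0=1$. Let $r>0$ be smooth on $M$, with $r=|z|$ on the ends and $r\le1$ elsewhere, and set
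\[
M_R=\{r\le R\},\qquad \|f\|_{H^k_s}=\|r^sf\|_{H^k}.
\]
Fix a smooth field of planes $\cV_x\subset\R^4$ complementary to $dX(T_xM)$ and equal to $\{0\}\times\C$ on each end. As in \cite{Li1}, we describe nearby surfaces as transversal graphs
\begin{equation}\label{graph}
F(t,x)=X(x)+v(t,x),\qquad v(t,x)\in\cV_x .
\end{equation}
On each end, $v$ is a complex valued function.

\begin{theorem}\label{main}
Let $X:M\to\C^2$ be a holomorphic immersion with planar ends. There are an integer $N$ and $\ep_0>0$ with the following property. If $v_0\in H^\infty$ is a section of $\cV$ and
\[
\|v_0\|_{H^{N+1}_3}\le\ep\le\ep_0,
\]
then SMCF has a unique global solution \eqref{graph} with $v\in C(\R;H^\infty)$ and $v(0)=v_0$. For all $t\in\R$,
\begin{equation}\label{result}
\|\nabla v(t)\|_{H^N}+\|v(t)\|_{L^\infty(M_1)}+\jp t^{\frac12}\|\bH(t)\|_{L^4}+\jp t^{\frac9{10}}\|\bH(t)\|_{L^\infty}\lesssim\ep .
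\end{equation}
As $t\to\pm\infty$, $v(t)$ converges in $C^2_{\rm loc}$ to $v_\pm$, where $X+v_\pm$ is an immersed complex curve with planar ends parallel to those of $X$. Moreover, there are functions $\phi_j^\pm$ on $\R^2$ with $\nabla\phi_j^\pm\in H^2$ such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\big\|\nabla\big(v(t)-v_\pm-e^{it\Delta}\phi_j^\pm\big)\big\|_{H^2(E_j)}=0,\qquad 1\le j\le m .
\end{equation}
\end{theorem}

The theorem applies to every smooth plane algebraic curve that meets the line at infinity transversally, hence to the generic curve of each degree $m$. Such a curve has $m$ ends, genus $\frac12(m-1)(m-2)$, and total curvature $\int|\bA|^2=4\pi m(m-1)$. Degree one is the plane of \cite{Li1}, and degree two includes the Lagrangian catenoid $zw=1$.

Call a minimal immersion $X$ with planar ends \emph{asymptotically stable} if, for some $N$, every $v_0\in H^\infty$ that is small in $H^{N+1}_3$ generates a solution $v\in C([0,\infty);H^\infty)$ such that $X+v(t)$ converges in $C^1_{\rm loc}$ to a minimal immersion with planar ends parallel to those of $X$.

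\begin{theorem}\label{class}
For a minimal immersion $X:M\to\R^4$ with planar ends, the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is asymptotically stable under SMCF.
\item[(b)] The second variation of area is nonnegative on compactly supported variations.
\item[(c)] $X$ is holomorphic for some orthogonal complex structure on $\R^4$.
\end{enumerate}
\end{theorem}

The implication (b)$\Rightarrow$(c) is a theorem of Micallef \cite{Mi}. We do not treat ends of higher multiplicity, such as the end of $w=z^2$, and we do not optimize $N$.

The proof combines energy estimates with dispersive decay, following Klainerman \cite{Kl} and Li \cite{Li1}. A curved background causes three difficulties. The equation has quadratic terms. The surface can drift through a family of complex curves, and zero energy resonances limit our control of this drift to a logarithmic rate. Finally, there are trapped geodesics, in general a fractal set of them, so linear decay estimates lose derivatives.

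We take as unknown the pullback $\psi$ of $dz\wedge dw$. It vanishes on all complex curves, has mean zero, and solves a scalar Schr\"odinger equation for the evolving metric. A similar first order reduction is used for Schr\"odinger maps near harmonic maps \cite{GKT}. For mean zero data we prove local decay at the integrable rate $t^{-1}\log^{-2}t$, familiar from planar scattering theory \cite{Mu,CD}. In our estimate the slowly decaying part loses no derivatives, and the part that loses derivatives decays like $t^{-5/4}$. In Duhamel's formula we freeze the metric at the time of observation. The first part is then absorbed by smallness, and the second by the slow variation of the metric.

This requires a high frequency resolvent bound that is uniform in the metric. For fixed negatively curved surfaces, much sharper bounds follow from the fractal uncertainty principle; see Bourgain--Dyatlov \cite{BD}, Dyatlov--Jin--Nonnenmacher \cite{DJN}, Vacossin \cite{Va} and Tao \cite{Tao}. We borrow from these works the idea of combining the porosity of the forward and backward trapped sets. Since a polynomial loss is acceptable here, we can obtain the uniform bound directly, by rescaling at a wave packet of maximal amplitude and applying Beurling's gap theorem.

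Section 2 derives the equation for $\psi$. Section 3 contains the local theory and the energy estimates, and Section 4 the linear decay estimate. Global existence is proved in Section 5. Section 6 proves scattering and Theorem \ref{class}. Three auxiliary lemmas are collected in the Appendix.

\medskip
\noindent{\bf Notations.} We fix a metric on $M$ that equals $|dz|^2$ on the ends. Unless another metric is indicated, $dx$, $\nabla$, $\dv$ and all norms refer to it. The flat Laplacian is $\Delta$. The metric induced by $X$ is $g_X$. The area form of a metric $g$ is $d\mu_g=\rho_g\,dx$, and $\bA$ is the second fundamental form. On $\R^2$ the weight in $H^k_s$ is $\jp x$; we write $L^2_s=H^0_s$ and $H^\infty=\bigcap_kH^k$. For $1\le a\le4$, $\chi_j^a$ is a smooth cutoff supported in $E_j\cap\{r\ge a+\frac13\}$ and equal to $1$ on $E_j\cap\{r\ge a+\frac23\}$. Functions supported in $E_j$ are also regarded as functions on $\R^2$. Implicit constants may depend on $X$, $\cV$ and $N$.

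\section{Master equation}

Let $I_1,I_2,I_3$ be orthogonal complex structures on $\R^4=\C^2$ such that $I_1I_2=I_3$ is multiplication by $i$ and the forms $\omega_a=\langle I_a\cdot,\cdot\rangle$ satisfy
\[
\Omega:=\omega_1+i\omega_2=dz\wedge dw .
\]
For $y\in\R^3$ put $I_y=\sum y_aI_a$. Let $F$ solve \eqref{smcf}, with induced metric $g$, and write $\partial_tF=J\bH+dF(W)$. For an oriented orthonormal tangent frame $e_1,e_2$, define $\nu\in\mathbb S^2$ by $\nu_a=\omega_a(e_1,e_2)$. Then $I_\nu e_1=e_2$, and $I_\nu=J$ on the normal plane. The second identity below is the self-dual part of the result of \cite{So1}.

\begin{lemma}
We have
\begin{equation}\label{gauss}
J\bH=-\sum_{k}I_{d\nu(e_k)}e_k,\qquad(\partial_t-W)\nu=\nu\times\Delta_g\nu,\qquad\partial_t\,d\mu_g=(\dv_gW)\,d\mu_g .
\end{equation}
\end{lemma}

\begin{proof}
Take a frame which is parallel at the given point. Differentiate $I_\nu e_1=e_2$ along $e_1$ and $I_\nu e_2=-e_1$ along $e_2$, and add. This gives the first identity. The third is the first variation formula, since $\langle J\bH,\bH\rangle=0$.

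For a linear map $B$ from the tangent plane to the normal plane, put $\Lambda(B)_a=\omega_a(Be_1,e_2)+\omega_a(e_1,Be_2)$. Then $\Lambda(B)\perp\nu$. Since $I_yI_\nu=I_{y\times\nu}$ for $y\perp\nu$, we have $\Lambda(JB)=\nu\times\Lambda(B)$. A normal velocity $V$ changes $\nu$ at the rate $\Lambda(\nabla^\perp V)$. Also $d\nu(e_k)=\Lambda(\bA(e_k,\cdot))$, so by the Codazzi equation the part of $\Delta_g\nu$ tangent to $\mathbb S^2$ is $\Lambda(\nabla^\perp\bH)$. As $J$ is parallel, the second identity follows.
\end{proof}

Until the proof of Theorem \ref{class}, $X$ is holomorphic. Its asymptotic planes are then complex lines. We choose the rigid motions on the ends with linear part in $SU(2)$, so that $\Omega$ is preserved and each $f_j$ is holomorphic. Let $F=X+v$ with $v\in C([0,T];H^\infty)$, and suppose that for a small $\ep_1\ge\ep$,
\begin{equation}\label{small}
\|\nabla v(t)\|_{H^N}+\|v(t)\|_{L^2(M_6)}\le\ep_1,\qquad 0\le t\le T.
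\end{equation}
Define $\psi$ by $F^*\Omega=\psi\,dx$. Then
\[
\varphi:=\nu_1+i\nu_2=\psi/\rho_g,\qquad\nu_3=\sqrt{1-|\varphi|^2}.
\]
In complex components,
\[
\psi\,dx=d(v^1dX^2-v^2dX^1)+dv^1\wedge dv^2 .
\]
The map $v\mapsto v^1dX^2-v^2dX^1$ is a real isomorphism from $\cV$ to the $(1,0)$-forms, on which $d=\bar\partial$ is elliptic. On the ends the formula becomes $\psi=-2i\bar\partial v$. Hence
\begin{equation}\label{ell}
\|\psi\|_{H^N}\lesssim\ep_1,\qquad\|\nabla v\|_{H^N}\lesssim\|\psi\|_{H^N}+\|v\|_{L^2(M_6)}+\ep_1^2 .
\end{equation}
By Stokes' theorem, $\int\psi(0)\,dx=0$ for the data of Theorem \ref{main}.

The vectors $\partial_tv$ and $W$ are obtained by splitting $J\bH$ along $\cV\oplus dF(TM)$. By \eqref{gauss}, all of $\bH,\partial_tv,W$ are therefore real linear in $d\varphi$, with coefficients depending smoothly on $dF$. On $E_j$ the surface is the graph of $u_j=f_j+v$, and $W$ is minus the horizontal part of a normal vector. So $W$ carries an extra factor $\nabla u_j$ there.

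From \eqref{gauss} we get the conservation laws
\begin{align}
\partial_t\psi&=\dv\big[i\rho_gg^{-1}(\nu_3\,d\varphi-\varphi\,d\nu_3)+\psi W\big],\label{cons1}\\
\partial_t\big((1-\nu_3)\rho_g\big)&=\dv\big[\rho_g(1-\nu_3)W-\rho_gg^{-1}\operatorname{Im}(\bar\varphi\,d\varphi)\big].\label{cons2}
\end{align}

Next we separate the part of $v$ that disperses from the part that does not. On the $j$-th copy of $\C$ put
\[
h_j=\frac1{\pi z}*(v\,\bar\partial\chi_j^2),\qquad v_j^\sharp=\chi_j^2v-h_j .
\]
For $r\ge3$ the function $h_j$ is holomorphic, and $|\nabla^kh_j|\lesssim_k r^{-1-k}\|v\|_{L^2(M_3)}$. Since $\bar\partial v_j^\sharp=\frac i2\chi^2_j\psi$,
\begin{equation}\label{riesz}
\nabla v_j^\sharp=\mathcal R(\chi_j^2\psi),\qquad\mathcal R=\tfrac i2\nabla\bar\partial^{-1},
\end{equation}
where $\mathcal R$ is a Calder\'on--Zygmund multiplier. Let $\Psi=(\psi,\chi_1^2\nabla v_1^\sharp,\dots,\chi_m^2\nabla v_m^\sharp)$. Then
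\begin{equation}\label{CZ}
\|\Psi\|_{W^{k,q}}\lesssim\|\psi\|_{W^{k,q}}\quad(1<q<\infty),\qquad\nabla u_j=\nabla v_j^\sharp+O(r^{-2})\quad(r\ge3),
\end{equation}
and the $O(r^{-2})$ term satisfies the same bound after differentiation. Define
\[
g^\flat=\Big(1-\sum_j\chi_j^3\Big)g+\sum_j\chi_j^3\big(1+|f_j'+h_j'|^2\big)|dz|^2 .
\]
This metric is conformal to $|dz|^2$ for $r\ge4$, and it depends only on $v|_{M_4}$. Moreover,
\begin{equation}\label{flat}
\|r^4(g^\flat-g_X)\|_{C^{N-2}}\lesssim\ep_1,\qquad\|r^4\partial_tg^\flat\|_{C^k}\lesssim\|\psi\|_{C^{k+2}}\quad(k\le N-4).
\end{equation}
Put
\[
\cL_t\psi=\rho_{g^\flat(t)}\,\Delta_{g^\flat(t)}\big(\psi/\rho_{g^\flat(t)}\big).
\]
This operator is in divergence form, and on the ends $\cL_t-\Delta$ has coefficients $O(r^{-4})$.

\begin{lemma}\label{masterlem}
Under \eqref{small},
\begin{equation}\label{master}
\partial_t\psi=i\cL_t\psi+\dv\cN .
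\end{equation}
Here $\cN$ is a finite sum of terms $b_1\Psi'\psi'$ and $b_2\Psi'\Psi'\psi'$, where $\psi'$ stands for a real component of $(\psi,\nabla\psi)$, $\Psi'$ stands for a real component of $(\Psi,\nabla\Psi)$, and
\[
\|r^2b_1\|_{C^{N-3}}+\|b_2\|_{C^{N-3}}\lesssim1 .
\]
\end{lemma}

\begin{proof}
The bracket in \eqref{cons1} equals
\[
ig^{-1}(d\psi-\psi\,d\log\rho_g)+i\rho_gg^{-1}\big((\nu_3-1)d\varphi-\varphi\,d\nu_3\big)+\psi W .
\]
The second term is cubic in $\psi'$. The third has the stated form by \eqref{CZ} and the description of $W$. If $g$ is replaced by $g^\flat$, the divergence of the first term is $i\cL_t\psi$. The error in this replacement has the stated form because
\[
g-g^\flat=\sum_j\chi_j^3\Big(2\operatorname{Re}\big(d(f_j+h_j)\,\overline{dv_j^\sharp}\big)+|dv_j^\sharp|^2\Big).\qedhere
\]
\end{proof}

\section{Local well-posedness and energy estimates}

\subsection{Local Cauchy problem}
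We use three facts from \cite{SS} about closed oriented surfaces in $\R^4$; for the third see also \cite[Lemma 3.1]{Li1}. Norms and derivatives of $\bA$ are the intrinsic ones.
\begin{enumerate}
\item The equation $\partial_tF=J\bH$ has a smooth solution for a time depending only on the area and on $\|\bA\|_{H^2}$ at $t=0$.
\item $\max|\bA|$ is bounded in terms of $\|\bA\|_{H^2}$ and a lower bound for the area.
\item Along the flow, $\frac d{dt}\int|\nabla^l\bA|^2d\mu\le C_l\max|\bA|^2\int|\nabla^l\bA|^2d\mu$.
\end{enumerate}

\begin{lemma}\label{local}
There is $\delta_*>0$ such that every $v_0\in H^\infty$ with $\|\nabla v_0\|_{L^\infty}\le\delta_*$ generates a unique solution \eqref{graph} with $v\in C([-T,T];H^\infty)$. The time $T>0$ depends only on an upper bound for $\|v_0\|_{H^{10}}$.
\end{lemma}

\begin{proof}
Choose $\delta_*$ so that $F_0=X+v_0$ is an immersion uniformly transversal to $\cV$. For large $R$, cut off each graph function in $R\le r\le2R$, and close each resulting flat end with a fixed smooth cap dilated by $R$. These closed immersed surfaces have $\|\bA\|_{H^l}$ bounded independently of $R$, for every $l$. Area is conserved. So by (1)--(3) their flows exist on a common time interval, with uniform bounds for all $\|\bA\|_{H^l}$.

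Integrating $\partial_tg=-2\langle J\bH,\bA\rangle$ and $\partial_tF=J\bH$, we find that $F(t)-F(0)$ is bounded in every $H^l$, uniformly in $R$. A subsequence converges locally to a solution on $M$ with $F-F_0\in C([-T,T];H^\infty)$. For small $T$ it is uniformly $C^1$-close to $F_0$, and the implicit function theorem reparametrizes it in the form \eqref{graph}.

For uniqueness, parametrize one solution with normal velocity, and write a second one, for a short time, as the graph of a normal field $\eta\in C_tH^\infty$ over the first. The linearization of $\bH$ is $\Delta^\perp$ plus a bounded potential. Hence
\[
\nabla_t^\perp\eta=J\Delta^\perp\eta+O(|\eta|)+O(|\nabla\eta|^2+|\nabla^2\eta|^2).
\]
The operator $J\Delta^\perp$ is skew-symmetric, and $\|\eta\|_{W^{2,4}}^2\lesssim\|\eta\|_{L^2}\|\eta\|_{H^6}$. Gronwall's inequality gives $\eta=0$.
\end{proof}

\subsection{Energy estimates}
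From now on $N$ is a large multiple of $6$, and
\[
n=N/2+3 .
\]

\begin{proposition}\label{energy}
Let $v_0$ be as in Theorem \ref{main}, and assume \eqref{small}. Then for $0\le t\le T$,
\begin{gather}
\|\nabla v(t)\|_{H^N}+\|v(t)\|_{L^2(M_6)}\lesssim\ep+\ep_1^2+\int_0^t\big(\|\psi\|_{H^n_{-2}}+\|\psi\|_{W^{n,40}}^2\big)ds,\label{en}\\
\|r\psi(t)\|_{H^{2N/3}}\lesssim\ep_1\jp t .\label{weight}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1. Low order and weighted bounds.} We have $1-\nu_3\approx|\psi|^2$, so \eqref{cons2} gives $\|\psi(t)\|_{L^2}\lesssim\ep$. We use the interpolation inequality
\[
\|r^{3\vartheta}f\|_{H^{(1-\vartheta)k}}\lesssim\|r^3f\|_{L^2}^\vartheta\|f\|_{H^k}^{1-\vartheta}.
\]
Let $y^2=\int r^6(1-\nu_3)\,d\mu_g$. By \eqref{cons2} and the case $k=3$, $\vartheta=\frac23$,
\[
(y^2)'\lesssim y\,\|r^2\psi\|_{H^1}\lesssim y^{5/3}\ep_1^{1/3}.
\]
This is justified by first replacing $r$ with $r/(1+r/R)$. So $y\lesssim\ep_1\jp t^3$, and the case $k=N$, $\vartheta=\frac13$ gives \eqref{weight}.

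{\bf Step 2. The top order energy.} Let $D$ be the pullback connection on $\nu^*T\mathbb S^2$, coupled to the Levi-Civita connection of $g$, and let $\Box=D^aD_a$. Put $\sT_1=D^a\partial_a\nu$ and $\sT_k=\Box^{k-1}\sT_1$. The norm $\|\sT_k\|_{L^2(d\mu_g)}$ does not depend on the parametrization, so we compute its derivative with $W=0$. Then $d\mu_g$ is constant, $\partial_t\nu=\nu\times\sT_1$, and
\[
[D_t,\Box]\,\xi=2D_a\big(\langle J\bH,\bA^{ab}\rangle D_b\xi\big)+D^a\big(\mathrm{Rm}(\partial_t\nu,\partial_a\nu)\xi\big)+\mathrm{Rm}(\partial_t\nu,\partial_a\nu)D^a\xi,
\]
where $\mathrm{Rm}$ is the curvature of $\mathbb S^2$. The same computation applies to $\sT_1$. By induction, $\sT=\sT_{N/2}$ satisfies
\[
D_t\sT-\nu\times\Box\sT=\mathcal E:=\sum_{a+b+c=N-1}\big(\nabla^a\bH*\nabla^b\bA*D^cd\nu+D^ad\nu*D^bd\nu*D^cd\nu\big).
\]
In this formula the superscripts count covariant derivatives, and $*$ denotes contraction with bounded coefficients. The operator $\nu\times\Box$ is skew-symmetric, so $\frac d{dt}\|\sT\|_{L^2(d\mu_g)}\lesssim\|\mathcal E\|_{L^2}$.

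Expand $\mathcal E$ in the fixed connection, using \eqref{gauss} and $\varphi=\psi/\rho_g$. Each term is a bounded coefficient times a product of factors $\nabla^l\psi$ $(l\ge0)$ and $\nabla^ldF$ $(l\ge1)$. Each order $l$ is at most $N$, and the orders add up to at most $N+2$. So at most one order exceeds $N/2+1$. Every factor is bounded in $L^2$, and those of order at most $N-2$ are bounded in $L^\infty$.

Each term has at least two factors $\nabla^l\psi$. On the ends it has at least three factors in all, since there $\bA$ is linear in $\nabla^2u_j$. By \eqref{CZ} we are left with two kinds of terms: those with a coefficient $O(r^{-2})$ and two factors $\nabla^l\psi$, and those with three factors $\nabla^l\Psi$. Put the factor of highest order in $L^2$ and the others in $L^\infty$. In the first case, one factor $\nabla^l\psi$ with $l\le N/2+1$ remains to absorb the weight. In the second case, two factors $\nabla^l\Psi$ with $l\le N/2+1$ remain. Sobolev embedding gives
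\[
\|\mathcal E\|_{L^2}\lesssim\|\psi\|_{H^n_{-2}}+\|\psi\|^2_{W^{n,40}} .
\]

{\bf Step 3. Coercivity.} The first two components of $\sT$, viewed as a complex number, equal $\Delta_g^{N/2}\varphi$ up to terms that are at least quadratic in $\varphi$ and contain at most $N$ derivatives. Also $\|g-g_X\|_{H^N}\lesssim\ep_1$. So these components equal $\Delta_{g_X}^{N/2}(\psi/\rho_{g_X})$ up to an error $O(\ep_1^2)$ in $L^2$. By ellipticity,
\[
\|\psi\|_{H^N}\lesssim\|\sT\|_{L^2}+\|\psi\|_{L^2}+\ep_1^2 .
\]
Finally, $\|\sT(0)\|_{L^2}\lesssim\ep$ and $\|\partial_tv\|_{L^2(M_6)}\lesssim\|\psi\|_{H^1_{-2}}$. Together with \eqref{ell}, these bounds prove \eqref{en}.
\end{proof}

\section{Linear decay estimates}

Set
\[
w_0(t)=\jp t^{-1}\log^{-2}(2+|t|),\qquad w_1(t)=\jp t^{-5/4}.
\]
Both weights are integrable. This section proves the following estimate.

\begin{proposition}\label{linear}
There are an integer $K$ and $\delta_0>0$ with the following property. Let $k\ge2$, and let $g$ be a smooth metric on $M$, conformal to $|dz|^2$ for $r\ge4$, with
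\[
\|r^4(g-g_X)\|_{C^K}\le\delta_0,\qquad\|g-g_X\|_{C^{k+K}}\le1 .
\]
If $\int f\,d\mu_g=0$, then, uniformly in $g$,
\[
\|e^{it\Delta_g}f\|_{H^k_{-2}}\lesssim_k w_0(t)\|f\|_{L^2_2}+w_1(t)\|f\|_{H^{k+K}_2}.
\]
\end{proposition}

\subsection{Absence of trapped quasimodes}
We will use the multiplier identity
\begin{equation}\label{mor}
\operatorname{Re}\big\langle-\Delta_gu,\ 2\nabla a\cdot\nabla u+(\Delta_ga)u\big\rangle=\int\Big(2\Hess a(\nabla u,\nabla\bar u)-\frac12(\Delta_g^2a)|u|^2\Big)d\mu_g,
\end{equation}
in which $a$ is real and all operations refer to $g$.

\begin{proposition}\label{quasi}
For each $R>1$ there is an integer $K_0$ with the following property. If $g$ is smooth, $\|g-g_X\|_{C^{K_0}(M_{R+1})}\le1/K_0$, $\lambda\ge K_0$, and $u\in H^2$ is supported in $M_R$, then
\[
\|u\|_{L^2}\le\lambda^{K_0}\|(\Delta_g+\lambda^2)u\|_{L^2}.
\]
\end{proposition}

\begin{proof}
If $X$ is a plane, this follows from \eqref{mor} with $a=|z|^2$. Assume that $X$ is not a plane, and that the statement fails. Then there is a sequence $(g,\lambda,u)$, whose index we suppress, such that
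\begin{equation}\label{qm}
g\to g_X\text{ in }C^\infty(M_{R+1}),\quad\lambda\to\infty,\quad\|u\|_{L^2}=1,\quad\|(\Delta_g+\lambda^2)u\|_{L^2}=O(\lambda^{-\infty}).
\end{equation}
All constants below are uniform along the sequence.

{\bf Step 1. Geometry.} The curvature of $g_X$ is $-\frac12|\bA|^2$, and its zeros are isolated. We may change $g$ outside $M_R$. Glue it to $g_X$ in $R<r<R+1$, restrict to $\{r<R+3\}$, and multiply by $e^{2\omega(r)}$. Here $\omega$ is smooth and convex, vanishes for $r\le R+2$, and satisfies $\omega''=(R+3-r)^{-2}$ near $R+3$. The new metric is complete, and its curvature $\cK$ is bounded with all derivatives. For the limit metric, $\cK\le0$ has finitely many zeros and is bounded away from zero near infinity. Hence there are $B,c_0>0$ such that
\[
-B^2<\cK\le o(1),\qquad\int_0^1\cK(\gamma(s))\,ds\le-c_0
\]
for all unit speed geodesics $\gamma$. There is also $d_0$ such that every point lies within distance $d_0$ of a point at distance at least $2$ from $M_R$.

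Consider the Riccati equation $\kappa'+\kappa^2+\cK=0$ along a geodesic. The bound $\kappa\le B$ is preserved forward in time, and $\kappa'\ge-B\kappa-\cK$ while $0\le\kappa\le B$. Put $c_1=e^{-B}c_0/2$. If $\kappa(s)\in[c_1,B]$, it follows that $\kappa\ge c:=e^{-B}c_1/2$ on $[s,s+1]$ and $\kappa(s+1)\ge c_1$. So a solution that takes the value $B$ stays in $[c,B]$ afterwards. Taking limits and reversing time, we obtain global solutions $\kappa^+\in[c,B]$ and $\kappa^-\in[-B,-c]$ along every geodesic.

Fix a point $x$, and let $\gamma_\alpha$ be the geodesic leaving $x$ at angle $\alpha$. In polar coordinates the metric pulls back to $ds^2+\sJ_\alpha(s)^2d\alpha^2$, where $\sJ''+\cK\sJ=0$, $\sJ(0)=0$, $\sJ'(0)=1$. By the above, $\kappa=\sJ'/\sJ$ satisfies $\kappa\ge c$ for $s>0$ and $\kappa\le C$ for $s\ge1$. Let $\Phi^s$ be the Hamiltonian flow of $\frac12|\xi|_g^2$. Normal Jacobi fields are combinations of $\sJ$ and $\exp\int\kappa^-$, whose logarithmic derivatives differ by at least $2c$. Therefore
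\begin{equation}\label{dphi}
\big\|d\Phi^{s-s'}\big(\Phi^{s'}(x,\alpha)\big)\big\|\lesssim\sJ_\alpha(s)/\sJ_\alpha(s'),\qquad1\le s'\le s .
\end{equation}
Differentiating the Riccati equation gives $\partial_s(\sJ^2\partial_\alpha\kappa)=-\sJ^2\partial_\alpha\cK=O(\sJ^3)$. Since $\sJ'\ge c\sJ$, we get $|\partial_\alpha\kappa|\lesssim\sJ$, and then $|\partial_\alpha\log\sJ|\lesssim\sJ$. That is,
\begin{equation}\label{distortion}
|\partial_\alpha(1/\sJ)|\le C_1 .
\end{equation}

{\bf Step 2. Holes at every scale.} We claim that for any $\alpha_0$ and any small $\delta$ there are $\alpha$ and an integer $t_*$ with
\begin{equation}\label{hole}
|\alpha-\alpha_0|\le\delta,\qquad\sJ_\alpha(t_*)\approx1/\delta,\qquad\dist(\gamma_\alpha(t_*),M_R)\ge1 .
\end{equation}
Choose $t_0$ with $\sJ_{\alpha_0}(t_0)=1/(2C_1\delta)$. By \eqref{distortion}, $\sJ_\alpha(t_0)\approx1/\delta$ for $|\alpha-\alpha_0|\le\delta$. For a large constant $C_2$ we then have $d_0/\delta<\sJ\lesssim1/\delta$ on the rectangle $|\alpha-\alpha_0|\le\delta$, $|s-t_0-C_2|\le d_0$. Every path of length at most $d_0$ starting from $\gamma_{\alpha_0}(t_0+C_2)$ lifts to this rectangle. Choose a path ending at distance at least $2$ from $M_R$, and round the final value of $s$ to an integer. This proves \eqref{hole}.

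Next we show that $u$ is negligible near this orbit. Fix $0<\varrho<\frac12$. For a set $\mathcal B$ in a fixed compact part of phase space, choose a cutoff $a_{\mathcal B}$ equal to $1$ on its $\lambda^{-\varrho}$-neighborhood and supported in its $2\lambda^{-\varrho}$-neighborhood. These cutoffs can be taken in a bounded subset of the symbol class $S_\varrho$, with semiclassical parameter $1/\lambda$. Put $\mathfrak n(\mathcal B)=\|\mathrm{Op}(a_{\mathcal B})u\|_{L^2}$. By \eqref{qm}, Egorov's theorem for time one and the composition formula in $S_\varrho$ (see \cite{Zw}) give, uniformly in $\mathcal B$,
\begin{equation}\label{egorov}
\mathfrak n(\mathcal B)\le C\,\mathfrak n(\mathcal B')+O(\lambda^{-\infty}),
\end{equation}
where $\mathcal B'$ is the $C\lambda^{-\varrho}$-neighborhood of $\Phi^1(\mathcal B)$.

Let $\delta\ge\lambda^{-1}$, let $1\le s_1\le t_*$ be an integer, and let $\mathcal B$ be the ball of radius $e_0=c_2\delta\sJ_\alpha(s_1)$ about $\Phi^{s_1}(x,\alpha)$. We claim that, for a small constant $c_2$,
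\begin{equation}\label{neg}
e_0\ge\lambda^{-\varrho}\quad\Longrightarrow\quad\mathfrak n(\mathcal B)=O(\lambda^{-\infty}).
\end{equation}
Iterate $\mathcal B\mapsto\mathcal B'$ starting at time $s_1$. Let $d_k$ be the maximal distance from $\Phi^k(x,\alpha)$ to a point of the set obtained at time $k$. Taylor's formula and \eqref{dphi} give
\[
d_k\lesssim\sum_{s_1\le l<k}\frac{\sJ_\alpha(k)}{\sJ_\alpha(l)}\,(e_0+d_l^2),\qquad k>s_1 .
\]
Since $\sJ_\alpha$ grows exponentially and $c_2$ is small, induction yields $d_k\lesssim e_0\sJ_\alpha(k)/\sJ_\alpha(s_1)\lesssim c_2$ for $k\le t_*$. Stop at the first $k\ge s_1$ with $\dist(\gamma_\alpha(k),M_R)\ge1$. The corresponding set lies away from the support of $u$. We have used \eqref{egorov} only $O(\log\lambda)$ times, so \eqref{neg} follows.

{\bf Step 3. Rescaling at a maximal wave packet.} A \emph{packet} with center $(x,\xi)$ and profile $Q\in\cS(\R^2)$ is a function given in a chart by a fixed cutoff times
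\[
e^{i\lambda\xi\cdot(x'-x)}Q\big(\lambda^{1/2}(x'-x)\big).
\]
Fix a finite atlas and a partition of unity near $M_R$. Let $\fm$ be the maximum of $|\langle u,p\rangle|$ over the packets $p$ with profile $e^{-|\cdot|^2/2}$ and arbitrary center in these charts, using the partition of unity as cutoffs. By \eqref{qm}, $u$ is microlocalized on $\{|\xi|_g=1\}$ up to $O(\lambda^{-\infty})$ in $L^2$. Plancherel's formula then shows that $\fm\ge\lambda^{-C}$, and that the maximum is attained at a center $(x,\xi)$ with $|\xi|_g\to1$.

Expanding a profile in Gaussian packets gives
\begin{equation}\label{packet}
|\langle u,p\rangle|\lesssim\fm\,\|Q\|_*,
\end{equation}
where $\|\cdot\|_*$ is a fixed Schwartz seminorm. A change of chart maps a packet with bounded frequency $\xi$ to a packet, and acts on profiles by a map that is bounded on $\cS$ uniformly in $\lambda$. So \eqref{packet} holds for bounded $\xi$ in any $C^\infty$-bounded family of charts.

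Apply $\Delta_g+\lambda^2$ to the maximizing packet $p$. The result is $\lambda^2(1-|\xi|_g^2)p$ plus a packet with profile $O(\lambda^{3/2})$. Pairing with $u$ gives $|\xi|_g=1+O(\lambda^{-1/2})$.

Let $\gamma=\gamma_{\alpha_0}$ be the geodesic from $x$ in the direction $\xi$. In Fermi coordinates $(s,y)$ on an immersed strip about $\gamma$,
\[
g=dy^2+\big(1-\cK(s)y^2+O(y^3)\big)ds^2 .
\]
Put $(S,Y)=\lambda^{1/2}(s,y)$. Let $p_Q$ be the packet $e^{i\lambda s}Q(S,Y)$, cut off near the origin. By \eqref{packet}, the functionals $Q\mapsto\fm^{-1}\langle u,p_Q\rangle$ converge along a subsequence to some $U\in\cS'(\R^2)$, uniformly on bounded subsets of $\cS$. Up to $O(\lambda^{-\infty})$, the maximizing packet is $p_Q$ with $Q$ in a bounded subset of $\cS$. Hence $U\ne0$. The profile of $(\Delta_g+\lambda^2)p_Q$ is $2i\lambda^{3/2}\partial_SQ+O(\lambda)$, so $\partial_SU=0$. Thus
\[
U=U(Y)\in\cS'(\R),\qquad U\neq0 .
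\]
We may also assume that the numbers $\kappa^\pm(0)$ for $\gamma$ converge, with limits $\kappa_\pm$. Then $\kappa_+-\kappa_-\ge2c$.

{\bf Step 4. Gaps.} Let $U_\pm$ be the Fourier transform of $e^{-i\kappa_\pm Y^2/2}U$. We claim that there is $c_3>0$ such that, for every integer $L\ge1$, each of $U_\pm$ vanishes on some interval of length $c_3L$ contained in $[-2L,2L]$. We treat $U_-$; for $U_+$ one reverses the direction of $s$.

Apply Step 2 with $\delta=L\lambda^{-1/2}$. Along a subsequence, $\lambda^{1/2}(\alpha-\alpha_0)$ converges to a point of $[-L,L]$. Let $I$ be the open interval of length $c_3L$ centered there, and let $\phi\in C_c^\infty(I)$. Put $\sJ=\sJ_{\alpha_0}$ and $\sZ=\exp\int_0^s\kappa^-$, so that $\sJ'\sZ-\sJ\sZ'=1$. Direct differentiation shows that
\[
\sw(s,Y)=\sZ^{-1/2}\int\phi(a)\exp\Big(\frac i2\kappa^-Y^2+\frac{iaY}{\sZ}-\frac{ia^2\sJ}{2\sZ}\Big)da
\]
solves
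\[
2i\partial_s\sw+\partial_Y^2\sw-\cK(s)Y^2\sw=0 .
\]
Each Schwartz seminorm of $\sw(s,\cdot)$ and of its $s$-derivatives is $O(e^{C|s|})$, where the exponent $C$ is independent of $\phi$.

We propagate this state for a short logarithmic time, as in \cite{CR}. Let $s_1=\lfloor\eta\log\lambda\rfloor$, with $\eta>0$ so small that each of the finitely many factors $e^{Cs_1}$ below is at most $\lambda^{1/4}$. Let $b$ be smooth, with $b=0$ on $(-\infty,-1]$ and $b=1$ on $[1,\infty)$. Let $\zeta(y)$ be a cutoff to the strip. Apply $\Delta_g+\lambda^2$ to
\[
\zeta(y)\big(b(S)-b(S-\lambda^{1/2}s_1)\big)e^{i\lambda s}\sw(s,Y).
\]
The result is $2i\lambda^{3/2}(p_0-p_1)$ plus a remainder. Here $p_0$ and $p_1$ are packets at $s=0$ and $s=s_1$, with profiles $b'(S)\sw(0,Y)$ and $e^{i\lambda s_1}b'(S)\sw(s_1,Y)$. By the equation for $\sw$ and a partition of unity in $S$, the remainder consists of $O(1)$ packets with profiles $O(\lambda e^{Cs_1})$ and $O(\lambda^{1/2}s_1)$ packets with profiles $O(\lambda^{1/2}e^{Cs_1})$, in the seminorm $\|\cdot\|_*$. Pair with the pullback of $u$ to the strip. By \eqref{qm} and \eqref{packet},
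\begin{equation}\label{transport}
\langle u,p_0\rangle=\langle u,p_1\rangle+o(\fm).
\end{equation}

At $s=s_1$, the substitution $a=\sZ q$ gives
\[
\sw=\sZ^{1/2}e^{i\kappa^-Y^2/2}\int\phi(\sZ q)\,e^{i(qY-\sJ\sZ q^2/2)}dq .
\]
Here $\sZ\le1$, and $\sJ\sZ=(\kappa-\kappa^-)^{-1}$ is bounded. Decompose the integral smoothly into unit intervals of $q$. The piece near $q=a/\sZ$ is an element of a bounded subset of $\cS$, translated to position $a\sJ$ and frequency $q+\kappa^-a\sJ=a\sJ'$. So $p_1$ is a sum of $O(e^{Cs_1})$ packets with profiles bounded in $\cS$. By the Jacobi equation, their centers lie within $O(\lambda^{-1}e^{Cs_1})$ of the points $\Phi^{s_1}(x,\alpha_0+\lambda^{-1/2}a)$, $a\in I$.

Since $\delta\sJ_\alpha(s_1)\to0$, we have $s_1<t_*$. By \eqref{distortion}, all these centers lie in the ball $\mathcal B$ of \eqref{neg}, provided $c_3$ is small compared with $c_2$. Its radius satisfies $e_0\gtrsim\lambda^{-1/2+c\eta}$. Thus \eqref{neg} applies with $\varrho=\frac12-\frac12c\eta$, and $\langle u,p_1\rangle=O(\lambda^{-\infty})$. Dividing \eqref{transport} by $\fm$ and passing to the limit, we find
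\[
\Big\langle U,\ e^{i\kappa_-Y^2/2}\int\phi(a)e^{iaY}da\Big\rangle=0 .
\]
So $U_-$ vanishes on $I$, as claimed.

{\bf Step 5. Conclusion.} Let $\kappa_*=\kappa_+-\kappa_->0$. Up to a nonzero constant, $U_-$ is the convolution of $U_+$ with $e^{-ia^2/(2\kappa_*)}$. So the Fourier transform of $e^{ia^2/(2\kappa_*)}U_-$ is a constant times a dilate of $e^{-ia^2/(2\kappa_*)}U_+$, and it vanishes on an interval. Lemma \ref{beurling} gives $U_-=0$. This contradicts $U\ne0$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}
We say that an operator valued function of $\tau$ is \emph{of class $w_i$} on an interval, with constant $B$, if it agrees there with $\int e^{it\tau}k(t)\,dt$ for some $k$ with $\|k(t)\|\le Bw_i(t)$. Since $w_i*w_i\lesssim w_i$, each class is closed under products. Write $\rho=\rho_g$, $\chi_j=\chi_j^4$ and $R(\tau)=(-\Delta_g-\tau)^{-1}$. Resolvents at real $\tau$ are limits from the upper half plane.

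{\bf Step 1. The flat resolvent.} On $\R^2$ we have $R_0(\tau)=i\int_0^\infty e^{it\tau}e^{it\Delta}dt$. Let $\Pi f$ be the constant function $\int f\,dx$. For $t\ge1$, the kernel of $e^{it\Delta}-(4\pi it)^{-1}\Pi$ is $O(t^{-5/4}|x-y|^{1/2})$. Hence
\[
R_0(\tau)=G(\tau)+\sigma(\tau)\Pi,\qquad\sigma(\tau)=\frac1{4\pi}\int_1^\infty e^{it\tau}\frac{dt}t,
\]
where $G:L^2_{7/4}\to L^2_{-2}$ is of class $w_1$ on $\R$. We have $\sigma'=-e^{i\tau}/(4\pi\tau)$, and $\sigma=-\frac1{4\pi}\log|\tau|+O(1)$ near $0$. So $\sigma$ is smooth away from $0$, and $\tau\sigma$ is locally of class $w_1$. The identity
\[
(1-\Delta)G=1+(1+\tau)G+\tau\sigma\Pi
\]
shows that $G:L^2_{7/4}\to H^2_{-2}$ is of class $w_1$ on unit intervals, with constant $O(\jp\tau)$.

The function $1/\sigma$ is of class $w_0$ near $0$. Indeed, let $\mu$ be $1/\sigma$ times a cutoff to a small neighborhood of $0$. Then
\[
|\tau\mu'|+|\tau^2\mu''|+|\mu(\tau)-\mu(-\tau)|\lesssim\log^{-2}|\tau| .
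\]
For large $|t|$, split $\int e^{-it\tau}\mu'\,d\tau$ at $|\tau|=1/|t|$. On the inner part write $e^{-it\tau}=1+O(|t\tau|)$, and on the outer part integrate by parts. Both contributions are $O(\log^{-2}|t|)$, which proves the claim.

{\bf Step 2. Positive energies.} If $(-\Delta_g-\tau)u=f$, then on $\R^2$
\[
(-\Delta-\tau)(\chi_ju)=\chi_j\rho f+V_ju,\qquad V_ju:=\tau(\rho-1)\chi_ju-[\Delta,\chi_j]u .
\]
The operator $V_j$ is bounded from $H^2_{-2}$ to $L^2_2$, and compact into $L^2_{7/4}$. Define
\begin{gather*}
P(\tau):H^2_{-2}(M)\to L^2(M_6)\oplus H^2_{-2}(\R^2)^m,\\
P(\tau)u=\Big((-\Delta_g-\tau)u|_{M_6},\ \big(\chi_ju-R_0(\tau)V_ju\big)_j\Big).
\end{gather*}
For $\operatorname{Im}\tau>0$ and $f\in L^2_2$,
\begin{equation}\label{PR}
P(\tau)R(\tau)f=\Big(f|_{M_6},\ \big(R_0(\tau)(\chi_j\rho f)\big)_j\Big).
\end{equation}

By interior ellipticity, $P(\tau)$ is bounded below modulo a compact operator. For real $\tau>0$ it is injective, by the following classical argument. If $P(\tau)u=0$, then $(\Delta_g+\tau)u=0$ on $M$. Green's formula gives $\sum_j\operatorname{Im}\langle R_0V_ju,V_ju\rangle=0$, so each $\widehat{V_ju}$ vanishes on the circle $|\xi|^2=\tau$. Agmon's division theorem \cite{Ag} then gives $u\in L^2$. Since $\tau(\rho-1)=o(1/r)$, Kato's theorem \cite{Ka} shows that $u$ vanishes near infinity, and unique continuation gives $u=0$.

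Thus $P(\tau)$ is bounded below, $R(\tau):L^2_2\to H^2_{-2}$ extends continuously to $\tau>0$, and \eqref{PR} persists. On a given compact subset of $(0,\infty)$, the operators $P(\tau)$ for $g$ and $g_X$ differ by $O(\delta_0)$. So there the lower bound is uniform in $g$ if $\delta_0$ is small.

{\bf Step 3. High energies.} We claim that there are $\tau_1$ and $C$ such that, uniformly in $g$,
\begin{equation}\label{high}
\|u\|_{H^2_{-2}}\lesssim\tau^C\|P(\tau)u\|,\qquad\tau\ge\tau_1 .
\end{equation}
First let $u=R(\lambda^2+i\eta)f$ with $0<\eta\le1$ and $\lambda$ large. Put $\Xi=\|f\|_{L^2_2}$ and $\Upsilon=\|u\|_{L^2_{-2}}$. The equation gives
\[
\eta\|u\|_{L^2}^2\lesssim\Xi\Upsilon,\qquad\eta\|u\|_{L^2}\|u\|_{H^1}\lesssim\lambda\Xi\Upsilon,\qquad\|u\|_{H^1_{-2}}\lesssim\lambda\Upsilon+\Xi .
\]
Let $y=(1-R_1/r)_+$, and take $a=a(r)$ with $a'=y^l$, where $l\ge6$. The Christoffel symbols of $g$ are $O(r^{-4})$. So for a large $R_1$, independent of $l$,
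\[
\Hess a\gtrsim y^lr^{-2}g,\qquad|\Delta_g^2a|+|\Delta_g(y^lr^{-2})|\lesssim_l y^{l-3}r^{-3}.
\]
Use \eqref{mor}, and also pair the equation with $y^lr^{-2}u$. This gives
\[
\int y^lr^{-2}\big(|\nabla u|^2+\lambda^2|u|^2\big)\lesssim\int y^{l-3}r^{-3}|u|^2+\lambda\Xi\Upsilon+\Xi^2 .
\]
The part of the integral on the right where $y^3\gg\lambda^{-2}$ is absorbed by the left side. The remaining part is $O(\lambda^{-2(l-3)/3}\Upsilon^2)$. This controls $u$ for $r\ge2R_1$. Apply Proposition \ref{quasi}, with $R=3R_1$, to $u$ times a cutoff equal to $1$ on $M_{2R_1}$. We get
\[
\Upsilon\lesssim\lambda^{K_0}\big(\Xi+(\lambda\Xi\Upsilon)^{1/2}+\lambda^{-(l-3)/3}\Upsilon\big).
\]
With $l=3K_0+6$ and $\lambda$ large, it follows that $\Upsilon\lesssim\lambda^{2K_0+1}\Xi$. Letting $\eta\to0$ and using ellipticity, we obtain a polynomial bound for $R(\tau):L^2_2\to H^2_{-2}$.

Now let $u\in H^2_{-2}$ be arbitrary, and write $P(\tau)u=(k_0,(k_j)_j)$. Put $u'=u-\sum_j\chi_jk_j$ and $f'=(-\Delta_g-\tau)u'$. On $E_j\cap\{r\ge5\}$ we have $u'=R_0V_ju$ and $\rho f'=\tau(\rho-1)k_j$. Hence $\|f'\|_{L^2_2}\lesssim\tau\|P(\tau)u\|$. The function $\chi_ju'-R_0V_ju$ has compact support, so $\chi_ju'=R_0(-\Delta-\tau)(\chi_ju')$. Therefore $P(\tau)u'=P(\tau)R(\tau)f'$, and $u'=R(\tau)f'$ by injectivity. This proves \eqref{high}.

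{\bf Step 4. Zero energy.} Let $\int f\,d\mu_g=0$, let $\tau\ne0$ be small and real, and let $u=R(\tau)f$. Put $\chi_0=1-\sum_j\chi_j$ and $c_j=\sigma(\tau)\int(\chi_j\rho f+V_ju)\,dx$. Since
\[
-\sum_j\int[\Delta,\chi_j]u\,dx=-\int\chi_0\Delta_gu\,d\mu_g=\int\chi_0(f+\tau u)\,d\mu_g,
\]
the mean zero condition gives $\sum_jc_j=\tau\sigma\ell(u)$. Here
\[
\ell(u)=\int\chi_0u\,d\mu_g+\sum_j\int(\rho-1)\chi_ju\,dx
\]
is bounded on $L^2_{-2}$. Thus $(u,c)\in H^2_{-2}\oplus\C^m$ solves
\begin{equation}\label{system}
\begin{aligned}
(-\Delta_g-\tau)u&=f\ \text{ on }M_6,&\qquad\chi_ju-GV_ju-c_j&=G(\chi_j\rho f),\\
\int V_ju\,dx-\frac{c_j}\sigma&=-\int\chi_j\rho f\,dx,&\sum_jc_j-\tau\sigma\ell(u)&=0 .
\end{aligned}
\end{equation}
By Step 1, the operators on both sides of \eqref{system} are of class $w_0$ near $\tau=0$. At $\tau=0$ we have $1/\sigma=\tau\sigma=0$.

The operator on the left is bounded below modulo a compact operator, and at $\tau=0$ it is injective. Indeed, for a solution of the homogeneous system, $u$ is harmonic on $M$, and $V_ju$ has compact support and mean zero. The kernel of $G(0)$ is $-\frac1{2\pi}\log|x-y|$ plus a constant. So $u\to c_j$ and $\nabla u=O(r^{-2})$ on $E_j$. Integration by parts shows that $u$ is constant. All $c_j$ equal this constant and their sum is zero, so $(u,c)=0$.

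The resulting lower bound is uniform for small $\delta_0$. By Lemma \ref{wiener}, there is $\tau_0>0$ such that $R(\tau)$, restricted to mean zero data, is of class $w_0$ on $(-\tau_0,\tau_0)$, uniformly in $g$.

{\bf Step 5. Summation.} Choose $\delta_0$ so small that the uniform bound of Step 2 holds on $[\tau_0/4,\tau_1]$. By \eqref{PR}, \eqref{high} and Lemma \ref{wiener}, $R$ is of class $w_1$ with constant $O(\jp\tau^C)$ on an interval of length $\gtrsim\jp\tau^{-C}$ about each $\tau\ge\tau_0/2$.

Take a partition of unity $\sum_{l\ge0}\beta_l=1$ on $[0,\infty)$, bounded in $C^\infty$, with $\beta_0$ supported in $(-\tau_0,\tau_0)$ and $\beta_l$ supported in $[\tau_0/2,\infty)\cap[l-1,l+1]$ for $l\ge1$. There are no nonzero harmonic functions in $L^2$, so Stone's formula reads
\[
\beta_l(-\Delta_g)e^{it\Delta_g}f=\frac1{2\pi i}\int e^{-it\tau}\beta_l(\tau)\Big(R(\tau)f-\overline{R(\tau)\bar f}\Big)d\tau .
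\]
We may insert a factor $(1+\tau)^q$ for any $q\in\mathbb Z$. For $l=0$, Step 4 and elliptic regularity bound the $H^k_{-2}$ norm by $C_kw_0(t)\|f\|_{L^2_2}$. For $l\ge1$, we split $\beta_l$ into polynomially many pieces and obtain
\[
\big\|(1-\Delta_g)^q\beta_l(-\Delta_g)e^{it\Delta_g}\big\|_{L^2_2\to L^2_{-2}}\lesssim_q l^{C+q}\,w_1(t),
\]
with an integer $C$ independent of $q$. Apply this to $(1-\Delta_g)^{\lceil k/2\rceil+C+2}f$ with $q\le-C-2$, use elliptic regularity, and sum over $l$. This proves Proposition \ref{linear}, with $K$ independent of $k$.\qed

\section{Proof of Theorem \ref{main}: global existence and decay}

Let $K$ be as in Proposition \ref{linear}. Take for $N$ a multiple of $6$ with $N\ge1000(K+20)$, and put
\[
n=N/2+3,\qquad n'=n+K+10\le2N/3 .
\]
Let $\ep_1=C_0\ep$, with $C_0$ large and to be chosen, and put $\ep_2=\ep+\ep_1^2$. We consider $t\ge0$. Negative times are treated in the same way, with the signs of $J$ and $i$ reversed in the evolution equations. Assume that on $[0,T]$
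\begin{equation}\label{boot}
\|\nabla v\|_{H^N}+\|v\|_{L^2(M_6)}+\jp t^{0.5}\|\psi\|_{W^{n,4}}+\jp t^{0.9}\|\psi\|_{W^{n,40}}\le\ep_1 .
\end{equation}
By Lemma \ref{local}, this holds for some $T>0$. We will show that the left side is $O(\ep_2)$, with a constant independent of $C_0$ and $T$. For functions of time we use the norm
\[
|a|_{\mathcal Y}=\int_0^T|a(t)|\,dt+\sup_{0\le t\le T}\jp t^{0.95}|a(t)| .
\]
Splitting the integral at $t/2$ shows that $\big|\int_0^tw_0(t-s)a(s)\,ds\big|_{\mathcal Y}\lesssim|a|_{\mathcal Y}$.

{\bf Step 1. The nonlinearity.} Interpolate the decay in \eqref{boot} with $\|\psi\|_{W^{N-1,q}}\lesssim\ep_1$, $2\le q<\infty$. Since $(n'+1-n)/(N-1-n)\le0.01$, we obtain from \eqref{CZ}
\begin{equation}\label{interp}
\|\Psi\|_{W^{n',\infty}}\lesssim\ep_1\jp t^{-0.89},\qquad\|\Psi\|_{W^{n',q}}\lesssim\ep_1\jp t^{-0.99(1-2/q)}\quad(2\le q\le4).
\end{equation}
Lemma \ref{masterlem} and \eqref{weight} now give
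\begin{equation}\label{nonl}
\begin{gathered}
\|\cN\|_{H^{n'-1}}\lesssim\ep_1^2\jp t^{-1.78},\qquad\|r\cN\|_{H^{n'-1}}\lesssim\ep_1^2\jp t^{-0.78},\\
\|\cN\|_{W^{n'-1,q}}\lesssim\ep_1^2\jp t^{-1.03}\qquad(\tfrac{40}{39}\le q\le2).
\end{gathered}
\end{equation}
For the quadratic terms we used that $r^{-2}\in L^q$ for all $q>1$, and, in the weighted bound, that $\|\Psi'\psi'\|_{H^{n'-1}}\lesssim\ep_1^2\jp t^{-0.89}$. For the cubic terms in the first line we put both factors $\Psi'$ in $L^\infty$. For the cubic terms with $q=\frac{40}{39}$ we put each factor in $L^{40/13}$, which gives the exponent $3\cdot0.99\cdot0.35>1.03$.

{\bf Step 2. Free waves on the ends.} Let $\psi_j$ solve, on $\R^2$,
\[
\partial_t\psi_j=i\Delta\psi_j+\dv(\chi_j^2\cN),\qquad\psi_j(0)=-2i\bar\partial(\chi_j^2v_0).
\]
The dispersive estimate and \eqref{nonl} yield
\begin{equation}\label{free1}
\|\psi_j(t)\|_{W^{n'-2,q}}\lesssim\ep_2\jp t^{-(1-2/q)},\qquad q=4,\ 40 .
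\end{equation}
Both the data and the source are divergences. By Lemma \ref{flatlem},
\[
\int_0^T\|\psi_j\|_{H^{n'-2}_{-2}}dt\lesssim\ep+\int_0^T\|\cN\|_{H^{n'-1}}^{1/4}\|r\cN\|_{H^{n'-1}}^{3/4}ds\lesssim\ep+\ep_1^2\int_0^T\jp s^{-1.03}ds .
\]
Since $L^{40}\subset L^2_{-2}$, we conclude that
\begin{equation}\label{free2}
\big|\,\|\psi_j\|_{H^{n'-2}_{-2}}\big|_{\mathcal Y}\lesssim\ep_2 .
\end{equation}

{\bf Step 3. Local decay.} Fix $b\in C_c^\infty(M)$ supported in $M_1$ with $\int b\,dx=1$, and put
\[
c(t)=\sum_j\int_{\R^2}(1-\chi_j^1)\psi_j\,dx,\qquad\theta=\psi-\sum_j\chi_j^1\psi_j-c(t)\,b .
\]
Then $c(0)=0$ and $c'=-i\sum_j\int(\Delta\chi_j^1)\psi_j\,dx$. By \eqref{master},
\[
\partial_t\theta=i\cL_t\theta+\mathcal F,
\]
where
\[
\mathcal F=\dv\Big(\big(1-\sum_j\chi_j^2\big)\cN\Big)+i\sum_j\Big((\cL_t-\Delta)(\chi_j^1\psi_j)+[\Delta,\chi_j^1]\psi_j\Big)-c'b+ic\,\cL_tb .
\]
The integrals of the commutator terms and of $-c'b$ cancel, and the other terms are divergences. So $\int\mathcal F\,dx=0$. Also $\theta(0)$ is supported in $M_3$, has mean zero, and is $O(\ep)$ in $H^N$. By \eqref{interp}, \eqref{nonl} and \eqref{free2},
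\begin{equation}\label{apriori}
\big|\,\|\mathcal F\|_{H_2^{n+K+2}}\big|_{\mathcal Y}\lesssim\ep_2,\qquad\|\theta(t)\|_{H_{-2}^{n+K+4}}\lesssim\ep_1\jp t^{-0.89}.
\end{equation}

Fix $t$, and write Duhamel's formula for the time independent operator $\cL_t$:
\[
\theta(t)=e^{it\cL_t}\theta(0)+\int_0^te^{i(t-s)\cL_t}\big[\mathcal F(s)+i(\cL_s-\cL_t)\theta(s)\big]ds .
\]
Every function to which the propagator is applied has mean zero with respect to $dx$. By \eqref{flat}, Proposition \ref{linear} applies with $g=g^\flat(t)$ and $k=n+2$, after conjugation by $\rho_{g^\flat(t)}$. Note that $\int_s^t\jp{s'}^{-0.89}ds'\lesssim(t-s)\jp t^{-0.89}$. So \eqref{flat}, \eqref{interp} and \eqref{apriori} give the two bounds
\begin{align*}
\|(\cL_s-\cL_t)\theta(s)\|_{L^2_2}&\lesssim\ep_1\|\theta(s)\|_{H^2_{-2}},\\
\|(\cL_s-\cL_t)\theta(s)\|_{H_2^{n+K+2}}&\lesssim\ep_1^2(t-s)\jp t^{-0.89}\jp s^{-0.89}.
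\end{align*}
We use the first with $w_0$ and the second with $w_1$. The second contributes at most
\[
C\ep_1^2\jp t^{-0.89}\int_0^t\jp{t-s}^{-1/4}\jp s^{-0.89}ds\lesssim\ep_1^2\jp t^{-1.03}.
\]
Hence $a(t)=\|\theta(t)\|_{H^{n+2}_{-2}}$ satisfies
\[
a(t)\lesssim\ep\,w_0(t)+\ep_1^2\jp t^{-1.03}+\int_0^tw_0(t-s)\Big(\|\mathcal F(s)\|_{H_2^{n+K+2}}+\ep_1a(s)\Big)ds .
\]
Thus $|a|_{\mathcal Y}\lesssim\ep_2+\ep_1|a|_{\mathcal Y}$. For small $\ep_1$ we conclude, using \eqref{free2}, that
\begin{equation}\label{locdecay}
\big|\,\|\theta\|_{H^{n+2}_{-2}}\big|_{\mathcal Y}+\big|\,\|\psi\|_{H^{n+2}_{-2}}\big|_{\mathcal Y}\lesssim\ep_2 .
\end{equation}

{\bf Step 4. Decay in $L^4$ and $L^{40}$.} On $M_3$ the required bounds follow from \eqref{locdecay}. In view of \eqref{free1}, it remains to estimate $\chi_j^2\theta$. It solves
\[
(\partial_t-i\Delta)(\chi_j^2\theta)=\mathcal G:=\chi_j^2\mathcal F+i\chi_j^2\cL_t\theta-i\Delta(\chi_j^2\theta),\qquad\big|\,\|\mathcal G\|_{H^n_2}\big|_{\mathcal Y}\lesssim\ep_2 .
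\]
Recall that $H^n_2\subset W^{n,q}$ for $1\le q\le2$. The free evolution of the data is $O(\ep\jp t^{-(1-2/q)})$ in $W^{n,q}$ for $q=4,40$. For $t\le1$ the Duhamel integral is $O(\ep_2)$ in both spaces. For $t\ge1$, its part over $[0,t/2]$ is $O(\ep_2t^{-(1-2/q)})$, by the time integrability of $\mathcal G$.

Let $\Theta$ be the part over $[t/2,t]$. The dispersive estimate and the dual Strichartz estimate give
\[
\|\Theta\|_{W^{n,40}}\lesssim\ep_2t^{-0.95}\int_{t/2}^t(t-s)^{-0.95}ds\lesssim\ep_2t^{-0.9},
\]
\[
\|\Theta\|_{H^n}\lesssim\|\mathcal G\|_{L^{4/3}([t/2,t];W^{n,4/3})}\lesssim\ep_2t^{-0.2}.
\]
Interpolation with weights $\frac{10}{19}$ and $\frac9{19}$ gives $\|\Theta\|_{W^{n,4}}\lesssim\ep_2t^{-10.8/19}\le\ep_2t^{-0.5}$. Altogether,
\begin{equation}\label{decay}
\jp t^{0.5}\|\psi\|_{W^{n,4}}+\jp t^{0.9}\|\psi\|_{W^{n,40}}\lesssim\ep_2 .
\end{equation}

{\bf Step 5. Closing the bootstrap.} By \eqref{en}, \eqref{boot} and \eqref{locdecay},
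\[
\|\nabla v\|_{H^N}+\|v\|_{L^2(M_6)}\lesssim\ep_2 .
\]
With \eqref{decay}, the left side of \eqref{boot} is at most $C(\ep+C_0^2\ep^2)$. Choose $C_0\ge4C$, and then $\ep_0$ small. This improves \eqref{boot} by a factor $\frac12$. Since $\|\partial_tv\|_{L^2}\lesssim\|\psi\|_{H^1}$, the norm $\|v\|_{H^{10}}$ stays bounded on bounded time intervals. Lemma \ref{local} and a continuity argument show that the solution is global, and that all the estimates of this section hold with $T=\infty$. Finally $|\bH|\lesssim|\psi|+|\nabla\psi|$, which gives \eqref{result}.

\section{Proof of scattering and of Theorem \ref{class}}

\subsection{Scattering}
By \eqref{locdecay}, $\partial_tv\in L^1([0,\infty);H^{n}_{-2})$. So $v(t)$ converges in $H^n_{\rm loc}$ to a section $v_+$. Since $\psi(t)\to0$, the immersion $X+v_+$ has $\nu=(0,0,1)$, that is, its tangent planes are complex lines. It is smooth by elliptic regularity.

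Let $h_j^+$ be defined from $v_+$ as $h_j$ is from $v$. Then $\nabla h_j(t)\to\nabla h_j^+$ in $H^2(\{r>3\})$. Also $\nabla v_j^\sharp(t)\to0$ uniformly for $r\ge3$, by \eqref{interp}. Hence $v_+-h_j^+$ is constant on $E_j\cap\{r>3\}$. So $X+v_+$ has planar ends parallel to those of $X$, and
\begin{equation}\label{last}
\big\|\nabla(v(t)-v_+)-\nabla v_j^\sharp(t)\big\|_{H^2(E_j\cap\{r>3\})}\to0 .
\end{equation}

By \eqref{master}, \eqref{nonl} and \eqref{locdecay},
\[
(\partial_t-i\Delta)(\chi_j^2\psi)\in L^1([0,\infty);H^2).
\]
Thus $\chi_j^2\psi-e^{it\Delta}\psi_j^+\to0$ in $H^2$ for some $\psi_j^+\in H^2$. Define $\phi_j^+$ by $\nabla\phi_j^+=\mathcal R\psi_j^+$. Then \eqref{riesz} and \eqref{last} give \eqref{scat} on $\{r>3\}$. On bounded sets, $\nabla(v(t)-v_+)$ and $\nabla e^{it\Delta}\phi_j^+$ both tend to zero in $H^2$. This completes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{class}}
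Assume (c). An orthogonal map carries the complex structure to the standard one. It preserves \eqref{smcf}, up to reversing time. So Theorem \ref{main} gives (a).

Assume (b). A surface with planar ends is complete and has quadratic area growth, so it is parabolic. Micallef \cite{Mi} proved that a complete, oriented, parabolic, stable minimal surface in $\R^4$ is holomorphic for some orthogonal complex structure. This gives (c).

It remains to show that (a) implies (b). Consider the renormalized area
\[
\mathcal A(v)=\int_M(d\mu_{X+v}-d\mu_X),
\]
where $d\mu_F$ is the area form induced by $F$. For $v\in H^\infty$ the integrand is $O(r^{-2}|\nabla v|+|\nabla v|^2)$, so the integral converges. Along a solution in $C([0,\infty);H^\infty)$, the tangential velocity satisfies $|W|\lesssim(r^{-2}+|\nabla v|)|\partial_tv|\in L^1$. By the last identity in \eqref{gauss}, $\mathcal A$ is conserved.

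Suppose that (a) holds and (b) fails. At a minimal immersion the second variation depends only on the normal part of the variation. So there is a smooth compactly supported section $v_1$ of $\cV$ with $\mathcal A(sv_1)<0$ for all small $s\ne0$. Let $X+v_+$ be the limit of the solution with data $sv_1$. On each end, $d\mu_{X+v}\ge dx$, and $d\mu_X-dx$ is integrable. Fatou's lemma gives
\[
\mathcal A(v_+)\le\mathcal A(sv_1)<0 .
\]

On the other hand, let $F$ be either $X$ or $X+v_+$. It is minimal, and on each end it is the graph of a bounded function with gradient $O(r^{-2})$. Since $\Delta_g|F|^2=4$,
\[
2\int_{M_R}d\mu_F=\int_{\partial M_R}\langle F,\mathbf n\rangle\,ds=2\pi mR^2+o(1)\qquad(R\to\infty),
\]
where $\mathbf n$ is the outer conormal. Subtracting the two identities gives $\mathcal A(v_+)=0$, a contradiction.\qed

\section{Appendix}

Beurling's gap theorem \cite[Chapter VII]{Ko} states the following. Let $\mu$ be a finite complex measure on $\R$ which vanishes on disjoint intervals $(a_k,b_k)$, with $0<a_1<b_1<a_2<\cdots$, $a_k\to\infty$, and $\sum_k(b_k-a_k)^2/a_k^2=\infty$. If $\widehat\mu$ vanishes on an interval, then $\mu=0$.

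\begin{lemma}\label{beurling}
Let $f\in\cS'(\R)$ and $c>0$. Suppose that for every integer $L\ge1$, $f$ vanishes on an interval of length $cL$ contained in $[-2L,2L]$. If $\widehat f$ vanishes on an interval, then $f=0$.
\end{lemma}

\begin{proof}
Each of these intervals contains one of length $cL/4$ at distance at least $cL/4$ from the origin. Along a rapidly increasing sequence of $L$, and after a reflection if necessary, they satisfy Beurling's condition. Convolve $f$ with a compactly supported approximate identity. Then multiply by $\zeta(\delta\,\cdot)$, where $\widehat\zeta\in C_c^\infty$ and $\zeta(0)=1$. The result is a Schwartz function, and the gaps of $f$ and $\widehat f$ shrink only slightly. By Beurling's theorem it vanishes. Passing to the limit gives $f=0$.
\end{proof}

The next lemma is a quantitative local form of Wiener's theorem. The use of such results to prove dispersive estimates goes back to Beceanu \cite{Be}.

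\begin{lemma}\label{wiener}
Let $w=w_0$ or $w_1$, and let $P(\tau)$ be operators between two Hilbert spaces. Suppose that $P$ is of class $w$ with constant $B\ge2$ on $|\tau-\tau_*|<d$, and that $\|u\|\le B\|P(\tau_*)u\|$. Then on some interval $|\tau-\tau_*|<\eta$, $P$ has a left inverse of class $w$ with constant $B'$. The numbers $\eta$ and $B'$ depend only on $B$ and $d$. If $w=w_1$, then $B'+\eta^{-1}\lesssim_dB^C$.
\end{lemma}

\begin{proof}
Take $\tau_*=0$, and write $P=\int e^{it\tau}k(t)\,dt$. Let $L$ be a left inverse of $P(0)$ of norm at most $B$. Let $\beta\in C_c^\infty$ equal $1$ on $[-1,1]$, and write $\beta(\tau/\eta)=\int e^{it\tau}b_\eta(t)\,dt$, where $\eta\le\min(1,d)$. The function $E(\tau)=\beta(\tau/\eta)L(P(0)-P(\tau))$ has kernel
\[
e(t)=L\int\big(b_\eta(t)-b_\eta(t-s)\big)k(s)\,ds .
\]
It satisfies
\[
\|e\|_{L^1}\lesssim B^2\int w(s)\min(1,\eta|s|)\,ds,\qquad\|e(t)\|\lesssim B^2\eta^{-1}w(t).
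\]
Choose $\eta$ so that $\|e\|_{L^1}\le\frac12$. For $w=w_1$, $\eta\approx B^{-8}$ suffices. In an $l$-fold convolution evaluated at $t$, one variable has size at least $|t|/l$, and $w(t/l)\lesssim l^2w(t)$. Hence
\[
\|e^{*l}(t)\|\lesssim l^32^{-l}B^2\eta^{-1}w(t).
\]
So $\beta(\tau/\eta)\sum_{l\ge0}E^lL$ is the required left inverse.
\end{proof}

Finally, on $\R^2$ we have the dispersive and Strichartz estimates
\[
\|e^{it\Delta}f\|_{L^q}\lesssim|t|^{-(1-2/q)}\|f\|_{L^{q'}}\quad(2\le q\le\infty),\qquad\|e^{it\Delta}f\|_{L^4_{t,x}}\lesssim\|f\|_{L^2}.
\]

\begin{lemma}\label{flatlem}
For a vector field $Y$ on $\R^2$,
\[
\int_0^\infty\|e^{it\Delta}\dv Y\|_{L^2_{-2}}\,dt\lesssim\|Y\|_{H^1}^{1/4}\,\|\jp xY\|_{L^2}^{3/4}.
\]
\end{lemma}

\begin{proof}
We have $L^4\subset L^2_{-1}$. By the Strichartz estimate, the integral over $[0,t_0]$ is $O(t_0^{3/4}\|Y\|_{H^1})$. For $t\ge t_0$ use
\[
2it\,e^{it\Delta}\dv Y=e^{it\Delta}(x\cdot Y)-x\cdot e^{it\Delta}Y .
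\]
The Strichartz estimate then bounds the integral over $[t_0,\infty)$ by $Ct_0^{-1/4}\|\jp xY\|_{L^2}$. Take $t_0=\|\jp xY\|_{L^2}/\|Y\|_{H^1}$.
\end{proof}

\end{document}
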